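\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]

\newcommand{\Tr}{\mathop{\rm Tr}\nolimits}
\newcommand{\cof}{\mathop{\rm cof}\nolimits}
\newcommand{\diag}{\mathop{\rm diag}\nolimits}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\newcommand{\lang}{\langle}
\newcommand{\rang}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\Gl}{\lambda}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Tbb}{\mathbb{T}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\Bb}{\mathbf{b}}
\newcommand{\Be}{\mathbf{e}}
\newcommand{\Bk}{\mathbf{k}}
\newcommand{\Bn}{\mathbf{n}}
\newcommand{\Bu}{\mathbf{u}}
\newcommand{\Bv}{\mathbf{v}}
\newcommand{\Bx}{\mathbf{x}}
\newcommand{\By}{\mathbf{y}}
\newcommand{\Bz}{\mathbf{z}}
\newcommand{\BA}{\mathbf{A}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\BF}{\mathbf{F}}
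\newcommand{\BG}{\mathbf{G}}
\newcommand{\BI}{\mathbf{I}}
\newcommand{\BK}{\mathbf{K}}
\newcommand{\BP}{\mathbf{P}}
\newcommand{\BR}{\mathbf{R}}
\newcommand{\BS}{\mathbf{S}}
\newcommand{\BX}{\mathbf{X}}
\newcommand{\BY}{\mathbf{Y}}

\begin{document}

\title{Bounds on the energy of cavities in a three dimensional neo-Hookean body, and the global minimality of radial cavitation, by the translation method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The translation method is used to bound from below the energy of an incompressible neo-Hookean body whose boundary undergoes an affine displacement that forces cavities to open. Nothing is assumed about the number, positions or shapes of the cavities. If the displacement is a uniform dilation, the bound equals the energy of the radially symmetric solution of Gent, Lindley and Ball. That solution is therefore a global minimizer, and the exact critical hydrostatic tension is $5\mu/2$, where $\mu$ is the shear modulus. The bound is optimal, more generally, whenever the two largest principal stretches are equal. For the remaining displacements it is complemented by an explicit upper bound.
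\end{abstract}

\noindent Keywords: cavitation, nonlinear elasticity, translation method, quasiconvexity

\section{Introduction}

A central question about rubber under tension is how much elastic energy must be spent to open holes of a given total volume in it. In the standard model, the incompressible neo-Hookean solid, a deformation $\Bu$ satisfies $\det\nabla\Bu=1$ and has energy density $\frac{\mu}{2}(|\nabla\Bu|^2-3)$. If the body is the unit ball and its boundary is dilated by a factor $\Gl>1$, the only radially symmetric deformation is
\begin{equation}\label{rad}
\Bu_\Gl(\Bx)=\big(|\Bx|^3+\Gl^3-1\big)^{1/3}\frac{\Bx}{|\Bx|}.
\end{equation}
It opens a spherical cavity at the center, and the tension that it requires tends to $5\mu/2$ as $\Gl\to1$. Gent and Lindley \cite{GL} used this critical load to explain the internal rupture of rubber, and Ball \cite{Ball} made \eqref{rad} and its compressible analogues the basis of a variational theory of cavitation. In both works the competing deformations are radial. To our knowledge it has remained open whether \eqref{rad} has the least energy among all deformations, and hence whether some other arrangement of cavities could appear at a lower load. The answer depends on the material: James and Spector \cite{JS} found classes of energies for which long thin voids destabilize the radial solution.

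The closest earlier result is due to Sivaloganathan and Spector \cite{SS}. By applying the isoperimetric inequality to the images of concentric spheres, they proved radial symmetry of minimizers, for a class of energies, when there is a single hole at the center. That argument does not cover several cavities. With arbitrary cavities allowed, M\"uller, Sivaloganathan and Spector \cite{MSS} and Bevan and Zeppieri \cite{BZ} obtained lower bounds on the critical load for certain compressible materials, but did not identify it. Henao and Serfaty \cite{HS} estimated the interaction of cavities when the growth exponent of the energy equals the dimension. For loads that are not hydrostatic, cavitation criteria were derived by Hou and Abeyaratne \cite{HA} from trial fields, and by Lopez-Pamies, Idiart and Nakamura \cite{LP1,LP2} from a special class of microstructures. Neither approach rules out competitors of lower energy.

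Our approach comes from the theory of composites. The translation method of Tartar, Murat, Lurie and Cherkaev \cite{Tartar,MT,LC,Milton} modifies an energy by a quadratic form whose integral is controlled by the boundary values. Kang and Milton \cite{KM} used it to estimate the volume of an inclusion in a three-dimensional conductor from measurements on its surface. One of their bounds rests on a null Lagrangian $\Tbb$ for gradients, and the other on a form $\Tbb'$ which is quasiconvex on divergence free fields. Two observations bring these tools to bear on cavitation. First, $\Tbb+\Tbb'$ is the identity. Second, the deformation gradient of an incompressible body is a gradient in the reference configuration and a divergence free field in the deformed one, where the cavities behave like an insulating phase. The energy thus splits into two parts, each of which can be bounded in its own configuration.

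In this paper we carry this out for a body of any shape with boundary values $\Bu=\BF\Bx$. Let $\Gl_1\le\Gl_2\le\Gl_3$ be the singular values of $\BF$, let $J=\det\BF\ge1$, and let $W(\BF)$ be the infimum of the average of $|\nabla\Bu|^2$. We prove that
\begin{equation}\label{main}
|\BF|^2+\Big(1-\frac1J\Big)\Theta^-(\BF)\ \le\ W(\BF)\ \le\ |\BF|^2+\Big(1-\frac1J\Big)\Theta^+(\BF),
\end{equation}
where, with $t_+=\max\{t,0\}$,
\begin{equation}\label{theta}
\Theta^-(\BF)=4\Gl_1\Gl_2-(\Gl_1+\Gl_2-\Gl_3)_+^2,\qquad
\Theta^+(\BF)=4\Gl_1\Gl_2-\Gl_1^2+2\Gl_1\Gl_2\log\frac{\Gl_3}{\Gl_2}.
\end{equation}
For $\BF=\Gl\BI$ the lower bound is attained by \eqref{rad}, which answers the question above. The two bounds coincide whenever $\Gl_2=\Gl_3$, and this gives the exact cavitation threshold along the whole family of equibiaxial stretches.

\section{Lower bounds}

\subsection{Derivation of the lower bounds}\label{sec:lower}

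Let $\Om\subset\Rbb^3$ be a bounded open set whose boundary has measure zero, and let $\lang\cdot\rang$ denote the average over $\Om$. For matrices we write $\BA:\BB=\sum_{ij}A_{ij}B_{ij}$ and $|\BA|^2=\BA:\BA$. The columns of $\nabla\Bu$ are the vectors $\p\Bu/\p x_j$. Given a matrix $\BF$ with $J=\det\BF\ge1$, let $\CA(\Om,\BF)$ be the set of maps $\Bu$ such that
\begin{itemize}
\item[(i)] $\Bu-\BF\Bx\in H^1_0(\Om;\Rbb^3)$;
\item[(ii)] $\det\nabla\Bu=1$ almost everywhere;
\item[(iii)] outside a set of measure zero, $\Bu$ is one-to-one and takes its values in $\BF\Om$.
\end{itemize}
Condition (iii) says that the body penetrates neither itself nor its surroundings. We do not need any stronger notion of invertibility, such as condition (INV) of M\"uller and Spector \cite{MS}, and the cavities are not restricted in any way. Define
\begin{equation}\label{W}
W(\BF)=\inf_{\Bu\in\CA(\Om,\BF)}\lang|\nabla\Bu|^2\rang .
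\end{equation}
It is shown in Section \ref{sec:att} that this does not depend on $\Om$. After rotating the reference and the deformed configurations we may suppose that $\BF=\diag[\Gl_1,\Gl_2,\Gl_3]$ with $0<\Gl_1\le\Gl_2\le\Gl_3$.

Fix $\Bu\in\CA(\Om,\BF)$. We use the area formula for Sobolev maps \cite{Haj}: there is a set $\Om_0\subset\Om$ of full measure such that, for every measurable $g\ge0$,
\begin{equation}\label{area}
\int_{\Om_0}g\,|\det\nabla\Bu|\,d\Bx=\int_{\Rbb^3}\ \sum_{\Bx\in\Om_0,\ \Bu(\Bx)=\By}g(\Bx)\,d\By,
\end{equation}
the integrand on the right being measurable. Removing a null set from $\Om_0$, we can arrange that (ii) and (iii) hold everywhere on it. Then $\Bu$ is a measure preserving bijection from $\Om_0$ onto a measurable set $M\subset\BF\Om$. The cavities form the set $C=\BF\Om\setminus M$, and their volume fraction in the deformed body is
\begin{equation}\label{frac}
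f=\frac{|C|}{|\BF\Om|}=1-\frac1J .
\end{equation}

We transport the deformation gradient to the deformed configuration by setting
\begin{equation}\label{G}
\BG(\By)=\begin{cases}\nabla\Bu(\Bu^{-1}(\By)), & \By\in M,\\ 0, & \By\in C,\\ \BF/J, & \By\notin\BF\Om.\end{cases}
\end{equation}
The columns of $\BG$ are divergence free in all of $\Rbb^3$. This is a form of the Piola identity for the inverse deformation, but it requires no regularity of the inverse or of the cavities. Indeed, extend $\Bu$ by $\BF\Bx$ outside $\Om$, and let $\psi\in C_c^\infty(\Rbb^3)$. Then $\psi\circ\Bu$ belongs to $H^1(\Rbb^3)$ and has compact support, so
\begin{equation}\label{div}
0=\int_{\Rbb^3}\frac{\p}{\p x_j}(\psi\circ\Bu)\,d\Bx
=\int_{\Rbb^3}\nabla\psi(\Bu)\cdot\frac{\p\Bu}{\p x_j}\,d\Bx
=\int_{\Rbb^3}\nabla\psi(\By)\cdot\BG(\By)\Be_j\,d\By .
\end{equation}
In the last step we used \eqref{area} in $\Om$ and the substitution $\By=\BF\Bx$ outside $\Om$. From \eqref{area} and (i) we also have
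\begin{equation}\label{mean}
\int_{\BF\Om}\BG\,d\By=\int_\Om\nabla\Bu\,d\Bx=|\Om|\BF,\qquad
\int_{\BF\Om}|\BG|^2\,d\By=\int_\Om|\nabla\Bu|^2\,d\Bx<\infty .
\end{equation}

The two translations are the symmetric fourth order tensors used in \cite{KM},
\begin{equation}\label{TT}
\Tbb\BP=(\Tr\BP)\BI-\BP^T,\qquad \Tbb'\BP=\BP+\BP^T-(\Tr\BP)\BI .
\end{equation}
They satisfy $\Tbb\BP+\Tbb'\BP=\BP$. Writing $Q(\BP)=\BP:\Tbb'\BP$ and noting that $\BP:\Tbb\BP=2\Tr\cof\BP$, we obtain the splitting
\begin{equation}\label{split}
|\BP|^2=2\Tr\cof\BP+Q(\BP).
\end{equation}

The first term is treated in the reference configuration. For a constant matrix $\BK$, the function $\Tr\cof(\BP\BK)$ is a linear combination of the $2\times2$ minors of $\BP$. The averages of these minors of $\nabla\Bu$ are determined by the boundary values, by integration by parts for smooth maps and by density in $H^1$. Hence
\begin{equation}\label{NL}
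\lang\Tr\cof(\nabla\Bu\,\BK)\rang=\Tr\cof(\BF\BK).
\end{equation}

The second term is treated in the deformed configuration. We recall from \cite{Tartar,Milton,KM} why
\begin{equation}\label{QC}
\int_{\Rbb^3}Q(\BY)\,d\By\ge0\quad\mbox{for every }\BY\in L^2(\Rbb^3;\Rbb^{3\times3})\mbox{ with divergence free columns.}
\end{equation}
If the third row of a real matrix $\BP$ vanishes, then
\begin{equation}\label{sos}
Q(\BP)=(P_{11}-P_{22})^2+(P_{12}+P_{21})^2+P_{13}^2+P_{23}^2\ge0 .
\end{equation}
Since $Q(\BR^T\BP\BR)=Q(\BP)$ for every rotation $\BR$, it follows that $Q(\BP)\ge0$ whenever $\Bk^T\BP=0$ for some $\Bk\ne0$. The Fourier transform of $\BY$ satisfies $\Bk^T\widehat\BY(\Bk)=0$. So $Q$ is non-negative on its real and imaginary parts, and \eqref{QC} follows from Plancherel's theorem.

We apply \eqref{QC} to $\BY=(\BG-\BF/J)\BK$. This field is square integrable and vanishes outside $\BF\Om$, and by \eqref{div} its columns are divergence free. Expanding the quadratic form, and using \eqref{mean}, $|\BF\Om|=J|\Om|$ and $Q(0)=0$, we get
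\begin{align}
0&\le\int_{\BF\Om}Q(\BG\BK)\,d\By-\frac2J\Big(\int_{\BF\Om}\BG\BK\,d\By\Big):\Tbb'(\BF\BK)+\frac{|\BF\Om|}{J^2}Q(\BF\BK)\nonumber\\
&=\int_\Om Q(\nabla\Bu\,\BK)\,d\Bx-\frac{|\Om|}{J}Q(\BF\BK).\label{key}
\end{align}
Combining \eqref{split}, \eqref{NL} and \eqref{key} gives
\begin{equation}\label{comb}
\lang|\nabla\Bu\,\BK|^2\rang\ge2\Tr\cof(\BF\BK)+\frac1JQ(\BF\BK)=|\BF\BK|^2-f\,Q(\BF\BK).
\end{equation}
Because $\lang\nabla\Bu\rang=\BF$, this says that $\lang|(\nabla\Bu-\BF)\BK|^2\rang\ge-fQ(\BF\BK)$. If the operator norm of $\BK$ is at most one, then $|\BP\BK|\le|\BP|$ for every $\BP$, and therefore
\begin{equation}\label{Kbound}
\lang|\nabla\Bu-\BF|^2\rang\ge-f\,Q(\BF\BK).
\end{equation}

It remains to choose $\BK$. For $\BK=\diag[1,1,s/\Gl_3]$ with $0\le s\le\Gl_3$ we have
\begin{equation}\label{choice}
-Q(\BF\BK)=2\Gl_1\Gl_2+2s(\Gl_1+\Gl_2)-\Gl_1^2-\Gl_2^2-s^2=4\Gl_1\Gl_2-(\Gl_1+\Gl_2-s)^2 .
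\end{equation}
The best value is $s=\min\{\Gl_3,\Gl_1+\Gl_2\}$, for which \eqref{choice} equals $\Theta^-(\BF)$. (The same two regimes are familiar from minimal compliance design in three dimensions \cite{Allaire}.) We have thus proved the following lower bound.

\begin{Thm}\label{thm:lower}
For every $\BF$ with $J=\det\BF\ge1$ and every $\Bu\in\CA(\Om,\BF)$,
\begin{equation}\label{LB}
\lang|\nabla\Bu|^2\rang-|\BF|^2=\lang|\nabla\Bu-\BF|^2\rang\ \ge\ \Big(1-\frac1J\Big)\Theta^-(\BF).
\end{equation}
\end{Thm}

Note that $\Theta^-(\BF)\ge3\Gl_1\Gl_2>0$. So, in view of \eqref{frac}, one can also read \eqref{LB} as an upper bound on the volume fraction of the cavities in terms of the excess energy.

\subsection{Special boundary conditions}

If $\BF=\Gl\BI$ with $\Gl\ge1$, then $\BK=\BI$ and $\Theta^-(\BF)=3\Gl^2$, and \eqref{LB} becomes
\begin{equation}\label{hyd}
\lang|\nabla\Bu|^2\rang\ge6\Gl^2-\frac3\Gl .
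\end{equation}

The boundary may also be moved to infinity. Let $\det\BF=1$, and let $\Bu\in H^1_{\rm loc}(\Rbb^3;\Rbb^3)$ be one-to-one almost everywhere, with $\det\nabla\Bu=1$ and $\nabla\Bu-\BF\in L^2(\Rbb^3)$. Define $M$ as before, and suppose that $C=\Rbb^3\setminus M$ has finite volume. Define $\BG$ by the first two lines of \eqref{G}.

For a test function $\psi$, the function $\psi\circ\Bu$ and its gradient vanish outside a set of finite measure. Thus $\psi\circ\Bu\in W^{1,1}(\Rbb^3)$, and \eqref{div} still holds. Applying \eqref{QC} to $(\BG-\BF)\BK$, which is square integrable, we obtain
\[
\int_{\Rbb^3}Q\big((\nabla\Bu-\BF)\BK\big)\,d\Bx+|C|\,Q(\BF\BK)\ge0 .
\]
The $2\times2$ minors of the square integrable gradient $\nabla\Bu-\BF$ have zero integral. By \eqref{split}, the first term is therefore the integral of $|(\nabla\Bu-\BF)\BK|^2$. With the same $\BK$ as before we conclude that
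\begin{equation}\label{inf}
|C|\le\frac1{\Theta^-(\BF)}\int_{\Rbb^3}|\nabla\Bu-\BF|^2\,d\Bx .
\end{equation}
In particular, for $\BF=\BI$ the total volume of the cavities is at most $\frac13\int|\nabla\Bu-\BI|^2$.

\section{Attainability of the bound (\ref{hyd})}\label{sec:att}

With $\BK=\BI$, the only inequality used in deriving \eqref{hyd} was \eqref{QC}, for the field $\BX=\BG-\Gl^{-2}\BI$. The form in \eqref{QC} is non-negative on the space of divergence free fields. It therefore vanishes at $\BX$ exactly when $\int\Tbb'\BX:\BY=0$ for every $\BY$ in that space. Thus \eqref{hyd} is attained if and only if
\begin{equation}\label{cond}
\mbox{the columns of }\Tbb'\BG\mbox{ are curl free in }\Rbb^3 .
\end{equation}

We now check this condition for the radial deformation \eqref{rad} of the unit ball $B$. Put $r=|\Bx|$, $\rho=(r^3+\Gl^3-1)^{1/3}$, $v=\rho/r$ and $\Bn=\Bx/r$. Since $d\rho/dr=v^{-2}$,
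\begin{equation}\label{radgrad}
\nabla\Bu_\Gl=v^{-2}\,\Bn\otimes\Bn+v\,(\BI-\Bn\otimes\Bn).
\end{equation}
The map $\Bu_\Gl$ is bounded and its gradient is $O(1/r)$, so $\Bu_\Gl\in\CA(B,\Gl\BI)$. In the deformed material $\rho=|\By|$ and
\[
\Tbb'\BG=(v^{-2}-2v)\,\Bn\otimes\Bn-v^{-2}(\BI-\Bn\otimes\Bn).
\]
This symmetric matrix is the gradient with respect to $\By$ of $\Bz=-(r^2/\rho)\Bn$, because $dr/d\rho=v^2$. The field $\Bz$ vanishes on the cavity wall, where $r=0$, and equals $-\Gl^{-2}\By$ on the outer boundary. Extend it by $0$ into the cavity and by $-\Gl^{-2}\By$ outside. The extension is continuous, and its gradient is $\Tbb'\BG$ in all three regions. So \eqref{cond} holds.

The energy can also be computed directly. From
\[
r^2|\nabla\Bu_\Gl|^2=2\rho^2+\frac{r^6}{\rho^4}=\frac{d}{dr}\Big(2r\rho^2-\frac{r^4}{\rho}\Big)
\]
we find
\begin{equation}\label{raden}
\lang|\nabla\Bu_\Gl|^2\rang=3\int_0^1r^2|\nabla\Bu_\Gl|^2\,dr=6\Gl^2-\frac3\Gl .
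\end{equation}

To pass to other bodies we use a gluing construction. Let $\Bv$ be a bi-Lipschitz map of $\overline\Om$ onto $\BF\overline\Om$ with $\Bv=\BF\Bx$ on $\p\Om$. Suppose that $\Om$ is, up to a null set, a countable disjoint union of open sets $\Om_k$ on which $\Bv=\BF_k\Bx+\Bb_k$. Choose $\Bu_k\in\CA(\Om_k,\BF_k)$ with $\sum_k\int_{\Om_k}|\nabla\Bu_k|^2<\infty$. Then
\begin{equation}\label{glue}
\Bu=\Bu_k+\Bb_k\ \mbox{ on each }\Om_k\qquad\mbox{defines an element of }\CA(\Om,\BF).
\end{equation}
In fact, $\Bu-\Bv=\sum_k(\Bu_k-\BF_k\Bx)$ converges in $H^1_0(\Om)$, and the pieces $\Om_k$ are mapped into the disjoint subsets $\Bv(\Om_k)$ of $\BF\Om$.

By Vitali's theorem, $\Om$ can be filled up to a null set with disjoint scaled translates of any other body $\Om'$. Taking $\Bv=\BF\Bx$, and for $\Bu_k$ scaled copies of a single element of $\CA(\Om',\BF)$, we see that every average energy which occurs on $\Om'$ also occurs on $\Om$. Hence $W(\BF)$ does not depend on the body. This covering argument is standard \cite{BM}. For $\Om'=B$ and the map $\Bu_\Gl$ it produces an assemblage of hollow spheres, as in \cite{Hashin,SS03}. Together with \eqref{hyd} and \eqref{raden} it gives our main result.

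\begin{Thm}\label{thm:radial}
For every $\Gl>1$, the radial cavitating deformation $\Bu_\Gl$ is a global minimizer of the neo-Hookean energy in $\CA(B,\Gl\BI)$. For every body $\Om$, the minimum of $\lang|\nabla\Bu|^2\rang$ over $\CA(\Om,\Gl\BI)$ exists and equals $6\Gl^2-3/\Gl$.
\end{Thm}

Since $\Bu_\Gl$ is a diffeomorphism away from the origin, it belongs to the narrower classes customary in cavitation theory, and is a minimizer there as well. It is not the only minimizer, as the assemblages show. However, all competitors have the same cavity volume. If a positive multiple of the perimeter of $C$ is added to the energy, the isoperimetric inequality therefore shows that $\Bu_\Gl$ is still a global minimizer, and that every minimizer has a single spherical cavity.

The constant $\frac13$ that follows \eqref{inf} is also optimal. Extend \eqref{rad} to all of $\Rbb^3$ and let $B_R$ be the ball of radius $R$. As $R\to\infty$, the antiderivative used for \eqref{raden} gives $\int_{B_R}(|\nabla\Bu_\Gl|^2-3)\to5|C|$, and the divergence theorem gives $\int_{B_R}(\nabla\cdot\Bu_\Gl-3)\to|C|$. Hence $\int|\nabla\Bu_\Gl-\BI|^2=5|C|-2|C|=3|C|$.

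The minimality of radial cavitation extends to every dimension $n\ge3$. There one replaces $Q$ by
\[
Q_n(\BP)=|\BP|^2-\frac{(\Tr\BP)^2-\Tr(\BP^2)}{n-2}.
\]
Suppose that the last row of $\BP$ vanishes, and let $\BS$ and $\BA$ be the symmetric and antisymmetric parts of its upper left block of size $n-1$. Then
\[
(\Tr\BP)^2-\Tr(\BP^2)=(\Tr\BS)^2-|\BS|^2+|\BA|^2\le(n-2)|\BS|^2+|\BA|^2\le(n-2)|\BP|^2 ,
\]
so \eqref{QC} holds for $Q_n$. The derivation of \eqref{Kbound} with $\BK=\BI$ is unchanged, and for $\BF=\Gl\BI$ it yields
\begin{equation}\label{ndim}
\lang|\nabla\Bu|^2\rang\ge\frac{n}{n-2}\big[(n-1)\Gl^2-\Gl^{2-n}\big].
\end{equation}
For the radial map with $\rho^n=r^n+\Gl^n-1$, the function $r^{n-1}|\nabla\Bu|^2$ is the derivative of $[(n-1)r^{n-2}\rho^2-r^{2n-2}\rho^{2-n}]/(n-2)$. So this map attains \eqref{ndim}.

\section{Upper bounds}

\subsection{Derivation of the upper bounds}

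We return to three dimensions and construct deformations of low energy for general $\BF$. A first trial field, of the kind used in \cite{HA}, is $\Gl^{-1}\BF\Bu_\Gl$ with $\Gl=J^{1/3}$. It belongs to $\CA(B,\BF)$. By symmetry and \eqref{raden} we have $\lang\nabla\Bu_\Gl(\nabla\Bu_\Gl)^T\rang=(2\Gl^2-1/\Gl)\BI$, and hence
\begin{equation}\label{HA}
W(\BF)\le|\BF|^2+\Big(1-\frac1J\Big)|\BF|^2 .
\end{equation}
In particular $W$ is finite, and by \eqref{LB} it equals $|\BF|^2$ when $J=1$. We improve \eqref{HA} by repeatedly layering cavitated material with intact material, in the spirit of the iterated constructions of \cite{LP1}.

The first step is to show that $W$ is convex in each diagonal entry. For now the $\Gl_i$ are positive but need not be ordered. Let
\[
\BF=\diag[\Gl_1,\Gl_2,\Gl_3]=\theta\BA+(1-\theta)\BB,\qquad \BA=\diag[a,\Gl_2,\Gl_3],\quad\BB=\diag[b,\Gl_2,\Gl_3],
\]
where $a<\Gl_1<b$ and $\det\BA\ge1$. Let $h\ge0$ be the continuous function of period one with $h(0)=0$, with slope $b-\Gl_1$ on $(0,1-\theta)$ and slope $a-\Gl_1$ on $(1-\theta,1)$. On the cube $\Om=(0,1)^3$, with $\epsilon=\Gl_1-a$ and $N$ a large integer, set
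\begin{equation}\label{lam}
\Bv(\Bx)=\BF\Bx+\min\Big\{\frac{h(Nx_1)}{N},\ \epsilon\dist(\Bx,\p\Om)\Big\}\,\Be_1 .
\end{equation}
This map is piecewise affine and equals $\BF\Bx$ on $\p\Om$. Its last two components are $\Gl_2x_2$ and $\Gl_3x_3$, while $\p v_1/\p x_1\ge a>0$. So it is a bi-Lipschitz map of the cube onto its image under $\BF$.

The gradient of $\Bv$ equals $\BA$ and $\BB$ on sets whose volumes are $\theta+O(1/N)$ and $1-\theta+O(1/N)$. On the rest of the cube it takes the values $\BF\pm\epsilon\,\Be_1\otimes\Be_j$, all of which have determinant at least one. We insert a nearly optimal deformation in each affine piece, using \eqref{glue}, and let $N\to\infty$. This gives
\begin{equation}\label{convex}
W(\BF)\le\theta W(\BA)+(1-\theta)W(\BB).
\end{equation}
The same argument applies to the other two entries.

It is convenient to use the variables $m_i=1/\Gl_i$, and to define $\Psi$, for $J>1$, by
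\begin{equation}\label{Psi}
W(\BF)=\frac{|\BF|^2}{J}+(J-1)\Psi(m_1,m_2,m_3).
\end{equation}
Theorem \ref{thm:radial} says that
\begin{equation}\label{start}
\Psi(m,m,m)=6m\qquad\mbox{for }0<m<1 .
\end{equation}
Now take $a=1/(\Gl_2\Gl_3)$, so that $\det\BA=1$, $W(\BA)=a^2+\Gl_2^2+\Gl_3^2$ and $J=\Gl_1/a$. Substituting \eqref{Psi}, we find
\[
\frac{W(\BF)-W(\BA)}{\Gl_1-a}=a-\frac{\Gl_2^2+\Gl_3^2}{\Gl_1}+\frac{\Psi(m_1,m_2,m_3)}{a}.
\]
By \eqref{convex}, the left hand side is a non-decreasing function of $\Gl_1>a$. Multiplying by $a$, we conclude that
\begin{equation}\label{step}
\Psi(m_1,m_2,m_3)\le\Psi(m_1',m_2,m_3)+\Big(\frac{m_2}{m_3}+\frac{m_3}{m_2}\Big)(m_1-m_1')
\end{equation}
whenever $0<m_1'\le m_1$ and $m_1m_2m_3<1$. The corresponding inequalities hold in $m_2$ and $m_3$.

Let the stretches be ordered again, so that $m_1\ge m_2\ge m_3$, and let $J>1$. Starting from $(m_3,m_3,m_3)$, we raise the first two arguments alternately, in small steps, until both reach $m_2$. We then raise the first argument to $m_1$. Along this path the product of the arguments never exceeds $m_1m_2m_3<1$, so \eqref{step} applies at each step. As the step size tends to zero the sums converge to an integral, and with \eqref{start} we obtain
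\begin{align*}
\Psi(m_1,m_2,m_3)&\le6m_3+2\int_{m_3}^{m_2}\Big(\frac t{m_3}+\frac{m_3}t\Big)dt+\Big(\frac{m_2}{m_3}+\frac{m_3}{m_2}\Big)(m_1-m_2)\\
&=4m_3+2m_3\log\frac{m_2}{m_3}+m_1\Big(\frac{m_2}{m_3}+\frac{m_3}{m_2}\Big).
\end{align*}
In terms of the stretches this reads
\[
J\Psi\le4\Gl_1\Gl_2+2\Gl_1\Gl_2\log\frac{\Gl_3}{\Gl_2}+\Gl_2^2+\Gl_3^2=\Theta^+(\BF)+|\BF|^2 .
\]
Since \eqref{Psi} can be written as $W(\BF)-|\BF|^2=(1-1/J)(J\Psi-|\BF|^2)$, this is the upper bound in \eqref{main}. Combining it with Theorem \ref{thm:lower}, we have the following result.

\begin{Thm}\label{thm:both}
The bounds \eqref{main} hold for every $\BF$ with $J=\det\BF\ge1$. If the two largest principal stretches are equal, $\Gl_1\le\Gl_2=\Gl_3$, then
\begin{equation}\label{exact}
W(\BF)=|\BF|^2+\Big(1-\frac1J\Big)\big(4\Gl_1\Gl_2-\Gl_1^2\big).
\end{equation}
\end{Thm}

The energy \eqref{exact} is approached by layers normal to the direction of least stretch, in which intact rubber alternates with assemblages of hollow spheres.

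Near a dilation the two bounds are close even when $\Gl_2<\Gl_3$. If $\Gl_3\le\Gl_1+\Gl_2$, the inequality $\log(1+t)\le t-t^2/2+t^3/3$ gives
\begin{equation}\label{gap}
\Theta^+(\BF)-\Theta^-(\BF)\le\frac{(\Gl_3-\Gl_1)(\Gl_3-\Gl_2)^2}{\Gl_2},
\end{equation}
which is of third order in the differences of the stretches. Also, $\log t\le t-1$ gives
\[
\Theta^+(\BF)\le|\BF|^2-(\Gl_2-\Gl_1)^2-(\Gl_3-\Gl_1)^2 .
\]
So for $J>1$ the estimate \eqref{HA} is optimal only for dilations.

\subsection{The onset of cavitation}

Let $\det\BF_0=1$. For any constant $p$, the homogeneous deformation $\BF_0\Bx$ is in equilibrium with the Cauchy stress $\mu\BF_0\BF_0^T+p\BI$, and the corresponding Piola stress is $\BS=\mu\BF_0+p\cof\BF_0$. We call this state stable against cavitation if no small change of the affine boundary values lets the load do more work, to first order, than the body must store. That is,
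\begin{equation}\label{stable}
\liminf_{\BF\to\BF_0,\ \det\BF\ge1}\ \frac{\frac\mu2\big[W(\BF)-W(\BF_0)\big]-\BS:(\BF-\BF_0)}{|\BF-\BF_0|}\ge0 .
\end{equation}
Since $J-1=\cof\BF_0:(\BF-\BF_0)+O(|\BF-\BF_0|^2)$, the numerator equals
\[
\frac\mu2\big[W(\BF)-|\BF|^2\big]-p\,(J-1)+O(|\BF-\BF_0|^2).
\]
The functions $\Theta^\pm$ are continuous, and $0\le J-1=O(|\BF-\BF_0|)$. The lower bound in \eqref{main} therefore gives \eqref{stable} when $p\le\frac\mu2\Theta^-(\BF_0)$. The upper bound, applied to $\BF=(1+t)\BF_0$ with $t\downarrow0$, shows that \eqref{stable} fails when $p>\frac\mu2\Theta^+(\BF_0)$.

For $\BF_0=\diag[\Gl^{-2},\Gl,\Gl]$ with $\Gl\ge1$ both thresholds equal $\frac\mu2(4/\Gl-1/\Gl^4)$. The exact principal Cauchy stresses at the onset of cavitation are then
\begin{equation}\label{crit}
\sigma_1=\mu\Big(\frac2\Gl+\frac1{2\Gl^4}\Big),\qquad
\sigma_2=\sigma_3=\mu\Big(\Gl^2+\frac2\Gl-\frac1{2\Gl^4}\Big).
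\end{equation}
At $\Gl=1$ all three equal $5\mu/2$. Thus no arrangement of cavities lowers the critical hydrostatic tension of Gent and Lindley. On the other hand $\sigma_1\to0$ as $\Gl\to\infty$, so a strongly stretched sheet cavitates under a small transverse tension.

Two questions are not answered here. When $\Gl_2<\Gl_3$ we have not determined $W(\BF)$. We expect that the upper bound is the true value and that a translation which is not quadratic will be needed to produce its logarithm, but we have no proof of this. Also, the derivation uses the neo-Hookean energy in \eqref{split} and incompressibility in \eqref{key}. It does not decide the minimality of radial cavitation for compressible materials or for other stored energies.

\end{document}
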